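\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathbf g}
\newcommand{\m}{\mathbf m}
\newcommand{\pr}{\partial}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\WW}{\mathcal W}
\newcommand{\PP}{\mathcal P}
\newcommand{\scri}{\mathscr I}
\newcommand{\gapp}{\mathbf g_{\mathrm{app}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Trapped surfaces from small critical data]{Trapped surfaces from vacuum data\\ with small critical Sobolev norm}
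\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\varepsilon>0$. We construct a smooth asymptotically flat solution $(g,k)$ of the maximal constraint equations on $\R^3$ which is $\varepsilon$-close to the trivial data in the scale-invariant space $(\dot H^{3/2}\cap L^\infty)\times\dot H^{1/2}$, and whose vacuum development contains a closed trapped surface and is null geodesically incomplete. This disproves the strong stability conjecture for Minkowski space in its critical Sobolev form. The result holds in all the critical Besov spaces $\dot B^{3/2}_{2,q}\times\dot B^{1/2}_{2,q}$ with $q>1$.

The proof nests many weak gravitational waves at widely separated scales. Their critical norms add in $\ell^q$, while the blue-shifts which they cause add in $\ell^1$. Two further weak waves pass through them and collide with a relative boost large enough to form a trapped surface. An extension procedure at critical regularity completes the data to $\R^3$.
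\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Cauchy problem and its scaling}

Maximal initial data on $\R^3$ for the Einstein vacuum equations $\Ric(\g)=0$ consist of a complete Riemannian metric $g$ and a symmetric $2$-tensor $k$ with
\begin{equation}\label{constraints}
R(g)=|k|_g^2,\qquad \Div_gk=0,\qquad \tr_gk=0 .
\end{equation}
Such data have a unique maximal globally hyperbolic development \cite{CBG}. The trivial data $(e,0)$, with $e$ the Euclidean metric, give Minkowski space.

The problem is invariant under the scaling
\begin{equation}\label{scaling}
(g,k)(x)\mapsto\big(g(\lambda x),\,\lambda k(\lambda x)\big),\qquad\lambda>0,
\end{equation}
and the Sobolev norm which this scaling preserves is
\begin{equation}\label{critical}
\|g-e\|_{\dot H^{3/2}(\R^3)}+\|k\|_{\dot H^{1/2}(\R^3)} .
\end{equation}

\subsection{The strong stability problem and the main theorem}

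We study the following question, which goes back to Klainerman \cite{Kl}.

\medskip
{\bf Strong stability problem.} \emph{If smooth asymptotically flat vacuum data are small in the norm \eqref{critical}, is their development causally geodesically complete?}
\medskip

The expectation that a scale-invariant smallness condition at this regularity suffices is known as the \emph{strong stability conjecture}; see \cite{Sh} \cite{SW} for recent statements. The question arises in several lines of work.
\begin{itemize}
\item Minkowski space is stable under perturbations which are small in weighted norms of higher order \cite{CK} \cite{Bi}, down to the scale-invariant rate of decay \cite{Sh}.
\item The bounded $L^2$ curvature theorem \cite{KRS} controls the time of existence at the level $H^2\times H^1$. Czimek localised it \cite{Cz2} by means of an extension procedure for \eqref{constraints}, which he expected to hold at every regularity above $3/2$ \cite{Cz1}. For gluing in that range see \cite{MOT}. A positive answer would give a scale-invariant continuation criterion.
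\item Trapped surfaces form from the vacuum data of \cite{Ch2} \cite{KLR} \cite{AL}. The data of An and Luk \cite{AL} are small in $H^s$ for $s<3/2$, but large in \eqref{critical}. Luk and Moschidis \cite{LM} showed that data which are small in $B^{3/2}_{2,1}\times B^{1/2}_{2,1}$ contain no trapped surface initially.
\item Scale-invariant smallness does give global regularity for the spherically symmetric Einstein-scalar field system in the bounded variation norm \cite{Ch1}, and for wave maps into spheres in the critical Sobolev norm \cite{Ta}.
\end{itemize}

We show that the answer is negative. A more precise statement is Theorem \ref{main}.

\begin{theorem}[Main theorem, rough version]\label{rough}
For every $\varepsilon>0$ there is a smooth asymptotically flat solution $(g,k)$ of \eqref{constraints} on $\R^3$ with
\[
\|g-e\|_{L^\infty}+\|g-e\|_{\dot H^{3/2}}+\|k\|_{\dot H^{1/2}}<\varepsilon
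\]
whose maximal development contains a closed trapped surface and is future null geodesically incomplete.
\end{theorem}

\textit{Remarks on the result.}
\begin{enumerate}
\item By scaling, the trapped surface forms in arbitrarily short time. So the norm \eqref{critical} gives no local control either, in contrast with \cite{KRS}.
\item The metric $g$ is uniformly close to $e$ and the slice is maximal. Thus the smallness does not come from degenerate coordinates or from a degenerate slice.
\item The theorem holds in $\dot B^{3/2}_{2,q}\times\dot B^{1/2}_{2,q}$ for every $q>1$. Klainerman's question leaves room for other scale-invariant norms, and in this family only $q=1$ remains possible. We prove nothing about $q=1$, nor about $H^s$ with $s>3/2$.
\item Trapped surfaces persist under small smooth perturbations of the data, so the examples form an open set in the smooth topology.
\end{enumerate}

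\subsection{Strategy of the proof of the main theorem}

If geometric optics multiplies the frequency of a wave by a factor, then it multiplies the critical norm by the same factor. We use this to reach a strong field from small data.

It is convenient to reverse time. We start from a past-trapped surface near the origin of $\R^{1+3}$, let its radiation travel outwards, and read off the data on $\{t=1\}$.

\begin{itemize}
\item {\bf Step A (insertion).} A radiating vacuum spacetime can be shrunk and inserted at a point near which a given background is flat. Its radiation follows the light cone of the point. The critical norm which it adds on $\{t=1\}$ is proportional to the frequency shift along the cone.
\item {\bf Step B (lenses).} We insert $O(N)$ waves of amplitude $O(1/N)$, each inside a flat part of the previous one and at a much smaller scale. Their total norm is $O(N^{1/q-1})$. Yet together they red-shift, by a prescribed factor $\eta\ll1$, all rays which leave the origin within an angle $\eta$ of \emph{either} of two opposite directions. A Lorentz boost can do this for one direction only.
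\item {\bf Step C (collision).} Two waves of small amplitude $a$, boosted in opposite directions by a large factor $1/\eta$, produce a trapped surface. Their radiation has critical norm $O(a/\eta)$ and lies in two cones of angle $O(\eta)$. After the red-shift of Step B its norm is $O(a)$.
\item {\bf Step D (extension).} These steps solve \eqref{constraints} on a ball. We extend the data to $\R^3$ and keep the critical norm small.
\end{itemize}

Several ingredients are known. Step A combines a high-frequency expansion, as in \cite{CB}, at the scaling of \cite{AL}, with Rendall's treatment of characteristic data \cite{Re}. The waves are solutions of Robinson and Trautman \cite{RT}. To first order they act on light rays by the superrotations of \cite{CL}; compare \cite{SZ}. The accumulation of a large deformation over many scales at small critical cost is familiar from the Euler equations \cite{BL}. Step C uses Penrose's plane wave limit \cite{Pe2}. That collisions of almost plane waves create singularities and trapped surfaces goes back to Penrose and Yurtsever, see \cite{Yu} \cite{EG}. Step D is an endpoint version of the theorem of \cite{Cz1}, proved with solution operators of the type introduced in \cite{MT} \cite{MOT} \cite{IMOT}.

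Section \ref{sec:prelim} collects notation and classical facts, and Section \ref{sec:statement} states the main theorem. Steps A to D occupy Sections \ref{sec:insertion} to \ref{sec:extension}. They are combined in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic notation and function spaces}

Let $\m$ be the Minkowski metric, with inertial coordinates $(t,x)$. We write future null vectors as $\xi=\lambda(1,\om)$ with $\lambda>0$ and $\om\in S^2$. The round metric and measure on $S^2$ are $\mathring\gamma$ and $d\om$. A closed spacelike surface is \emph{trapped} if both future null expansions are negative, and \emph{past-trapped} if both past null expansions are negative.

Fix $q\in(1,\infty)$. Constants in $\lesssim$ depend only on $q$ and on the function $f$ fixed in Section \ref{sec:RT}. A family of smooth functions is $O(\de^\infty)$ if each derivative is $O(\de^N)$ for every $N$.

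Let $B_q=B^{1/2}_{2,q}(\R^3)$, with norm $\|v\|_{B_q}^q=\sum_{j\ge0}2^{jq/2}\|P_jv\|_{L^2}^q$ in terms of the inhomogeneous Littlewood--Paley projections. It is the real interpolation space $(L^2,H^1)_{1/2,q}$, and $B_2=H^{1/2}$. In particular
\begin{equation}\label{interp}
\|v\|_{B_q}\lesssim\|v\|_{L^2}^{1/2}\|v\|_{H^1}^{1/2}.
\end{equation}
If $v\in B_q$ and $v_\de\to v$ in $L^2$, then each $P_j(v_\de-v)$ tends to zero. Hence
\begin{equation}\label{orth}
\limsup_{\de\to0}\|v_\de\|_{B_q}^q\le\|v\|_{B_q}^q+\limsup_{\de\to0}\|v_\de-v\|_{B_q}^q .
\end{equation}

We call smooth data \emph{asymptotically flat} if $\langle x\rangle^{|\alpha|-1}\pr^\alpha(g-e)$ and $\langle x\rangle^{|\alpha|}\pr^\alpha k$ lie in $L^2(\R^3)$ for all $\alpha$. This is the condition of \cite{Cz1}, imposed at every order.

\subsection{Bondi--Sachs coordinates}

Near a foliation by null hypersurfaces $\{u=\mathrm{const}\}$ with spherical sections and positive expansion, a metric can be written as
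\begin{equation}\label{BS}
\g=-\frac Vre^{2\beta}du^2-2e^{2\beta}du\,dr+r^2h_{AB}(d\theta^A-b^Adu)(d\theta^B-b^Bdu),
\end{equation}
where $\det h=\det\mathring\gamma$. Then $\g^{uu}=\g^{uA}=0$ and $\g^{ur}=-e^{-2\beta}$. The vacuum equations have the following structure \cite{Sa} \cite{MW}.

\begin{itemize}
\item[(B1)] The \emph{hypersurface equations} contain no $u$-derivatives. They are linear ordinary differential equations in $r$. They determine $\beta$, $b$ and $V$ in turn from $h$ and from the values of $\beta,b,\pr_rb,V$ at one radius.
\item[(B2)] The \emph{evolution equation} has the form
\[
\big[\pr_r(r\,\pr_uh)\big]^{\mathrm{tf}}=\mathcal E(h,\beta,b,V).
\]
Here $\mathrm{tf}$ is the $h$-tracefree part and $\mathcal E$ contains no $u$-derivatives.
\item[(B3)] Call these the \emph{main equations}. By the Bianchi identities, one of the other four components of the Einstein tensor is a linear differential expression in the main equations. The last three solve a linear system of ordinary differential equations in $r$, whose sources are such expressions.
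\end{itemize}

If $X$ is an $h$-tracefree symmetric tensor with $[\pr_rX]^{\mathrm{tf}}=0$, then
\begin{equation}\label{isometry}
\pr_r|X|_h^2=0 .
\end{equation}
Indeed, the square of $X$ is a multiple of $h$, and $\tr_h\pr_rh=0$.

\subsection{Sources}\label{sec:sources}

\begin{definition}
A \emph{source} is a smooth vacuum spacetime with the following properties. It contains a region $\{t-|x|>u_0\}$ of Minkowski space. It has a smooth conformal boundary $\scri$ at future null infinity, and every generator of $\scri$ enters, to the future, the boundary of this Minkowskian region. A \emph{cut} is a smooth sphere in $\scri$ which meets each generator once, transversally.
\end{definition}

Fix a cut. By the classical construction of \cite{TW}, see also \cite{Ge} \cite{MW}, there are coordinates \eqref{BS} on a region $\{u\ge0,\ r\ge R\}$ such that $\{u=0\}$ ends on the cut and
\begin{equation}\label{falloff}
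r(h-\mathring\gamma),\quad r\beta,\quad r^2b,\quad V-r\qquad\text{are smooth in }(u,1/r,\theta).
\end{equation}
They are found by solving ordinary differential equations along $\scri$ and along null geodesics issuing from it. So they depend smoothly on parameters.

We normalise them by the inertial frame of the Minkowskian region. For $u\ge u_1$, with $u_1$ large, they are then related to that frame by
\begin{equation}\label{Phi}
(t,x)=(u+r,r\theta)+Y(1/r,\theta),
\end{equation}
where the smooth function $Y$ is determined by the cut. We use \eqref{Phi} to define $(t,x)$ for all $u\ge0$. The union of $\{u\ge0,\ r\ge R\}$ and the Minkowskian region, with $u_0$ increased if necessary, thereby becomes a subset of $\R^{1+3}$. We call it the \emph{outer region}.

The \emph{radiation field} is the tracefree tensor
\[
c(u,\theta)=\lim_{r\to\infty}r\big(h(u,r,\theta)-h(u_1,r,\theta)\big),\qquad u\ge0 .
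\]
It vanishes for $u\ge u_1$. We always fix a smooth compactly supported tracefree extension to $\R\times S^2$, still called $c$, and set
\[
\NN(c)=\Big(\int|\pr_uc|^2\,du\,d\om\Big)^{1/4}\Big(\int|\pr_u^2c|^2\,du\,d\om\Big)^{1/4}.
\]

The news $\pr_uc$, as a covariant tensor on $\scri$, does not depend on the cut or on the inertial frame \cite{Ge}. Suppose that we multiply lengths by $L$ and change the frame, so that $(1,\om)$ becomes $\lambda(\om)(1,\om')$. Then $du$ along the generators, $d\om$ and $|\pr_uc|$ are multiplied by $L\lambda^{-1}$, $\lambda^{-2}$ and $\lambda^2$. Hence
\begin{equation}\label{boostlaw}
\begin{aligned}
|\pr_uc|^2\,du\,d\om\quad&\text{is multiplied by }L\lambda,\\
|\pr_u^2c|^2\,du\,d\om\quad&\text{is multiplied by }L^{-1}\lambda^3.
\end{aligned}
\end{equation}

\subsection{Robinson--Trautman sandwich waves}\label{sec:RT}

Write $\m=-2dX^+dX^-+|dX^\perp|^2$. On $\{X^+>0\}$ define coordinates $(w,\rho,z)$, with $z\in\R^2$, by
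\[
X^+=\rho,\qquad X^\perp=\rho z,\qquad X^-=w+\tfrac12\rho|z|^2 .
\]
Then $\m=-2dw\,d\rho+\rho^2|dz|^2$, and $\{w>0\}$ is the chronological future of $X=0$.

Fix $f\in C^\infty(\R)$ which is positive on $(-1,0)$, has one critical point there, and vanishes elsewhere. For $a\in\R$ let
\begin{equation}\label{RT}
\g^a=-2dw\,d\rho-2\rho\,\pr_w\phi\,dw^2+\rho^2e^{2\phi}|dz|^2,\qquad\phi=af(w)(z_1^2-z_2^2).
\end{equation}
Since $\phi$ is harmonic in $z$, this is a vacuum metric of the Robinson--Trautman family with zero mass parameter \cite{RT}. It equals $\m$ outside $\{-1\le w\le0\}$, and $dw$ is null. With $\ell=1/\rho$, the conformal metric
\begin{equation}\label{RTconf}
\ell^2\g^a=2dw\,d\ell-2\ell\,\pr_w\phi\,dw^2+e^{2\phi}|dz|^2
\end{equation}
is smooth up to $\scri=\{\ell=0\}$ and depends smoothly on $a$. Finally, $\g^a-\m=O(|z|^2)$. So the line
\begin{equation}\label{axis}
\{\rho=1,\ z=0\}
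\end{equation}
is a null geodesic with affine parameter $w$.

\section{Precise statement of the main theorem}\label{sec:statement}

\begin{theorem}[Main theorem, precise version]\label{main}
Let $1<q<\infty$ and $\varepsilon>0$. There is a smooth asymptotically flat solution $(g,k)$ of \eqref{constraints} on $\R^3$ with
\begin{equation}\label{small}
\|g-e\|_{L^\infty}+\|(\pr g,k)\|_{B^{1/2}_{2,q}}<\varepsilon
\end{equation}
whose maximal globally hyperbolic development has the following properties.
\begin{enumerate}
\item It contains an embedded trapped sphere in the future of the initial slice, at Lorentzian distance less than $\varepsilon$ from it.
\item It contains a future-inextendible null geodesic which leaves the initial slice with unit energy and has affine length less than $\varepsilon$.
\end{enumerate}
\end{theorem}

The case $q=2$ gives Theorem \ref{rough}, and the case $q=\infty$ follows by inclusion.

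\section{The insertion of a source}\label{sec:insertion}

\begin{definition}\label{def:background}
A \emph{background} is a smooth metric $\g$ on $[0,T]\times\R^3$, for some $T>1$, with the following properties.
\begin{enumerate}
\item $|\g-\m|<1/100$ everywhere, and $\g=\m$ near the origin and for large $|x|$.
\item The future null geodesics from the origin form, for $0<t\le T$, a smooth embedded null hypersurface $\HH$ with positive expansion.
\item In a neighbourhood of the compact solid cone $\DD$ bounded by $\HH$, the metric is vacuum and the slice $\{t=1\}$ is maximal.
\item The sphere $\HH\cap\{t=1\}$ lies in $\{1/2<|x|<2\}$, encloses the origin and has positive Gauss curvature in $(\R^3,e)$.
\end{enumerate}
We write $v[\g]=(\pr g,k)$, where $(g,k)$ are the data induced on the whole slice $\{t=1\}$. For a future null vector $\xi$ at the origin, let $\gamma_\xi$ be its geodesic and let $E(\xi)$ be the value of $dt(\dot\gamma_\xi)$ at $t=1$. We call $E$ the \emph{frequency function}, and put $E(\om)=E((1,\om))$.
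\end{definition}

Minkowski space is a background, with frequency function $E_0(\lambda(1,\om))=\lambda$. To \emph{rescale by $\de$} a metric on a subset of $\R^{1+3}$ means to evaluate its components at $(t/\de,x/\de)$. The aim of this section is the next result.

\begin{theorem}[Insertion theorem]\label{thm:insertion}
Let $\g$ be a background. Fix a source, a cut and an extended radiation field $c$. There are $t_0\in(0,1/4)$ and $T'\in(1,T)$ such that for all small $\de>0$ there are a smooth metric $\g_\de$ on $[t_0,T']\times\R^3$, equal to $\m$ for large $|x|$, and a compact region $\DD_\de$ with the following properties.
\begin{enumerate}
\item $\g_\de\to\g$ uniformly. The lateral boundary of $\DD_\de$ is null for $\g_\de$ and converges smoothly to $\HH$. In $\DD_\de$ the metric $\g_\de$ is vacuum and $\{t=1\}$ is maximal.
\item Near $t=t_0$, the pair $(\DD_\de,\g_\de)$ is the outer region of the source, rescaled by $\de$.
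\item $v[\g_\de]\to v[\g]$ in $L^2\cap L^4$. If $\Omega\subset S^2$ is the projection of the support of $c$, then
\begin{equation}\label{cost}
\limsup_{\de\to0}\big\|v[\g_\de]-v[\g]\big\|_{B_q}\lesssim\NN(c)\,\sup_{\om\in\Omega}E(\om).
\end{equation}
\end{enumerate}
\end{theorem}

It is essential that the constant in \eqref{cost} does not depend on the background. In the proof, the constants in $O(\cdot)$ and those called $C$ may depend on the background and the source, but not on $\de$.

\subsection{The approximate solution}\label{sec:formal}

Choose $r_0<1/10$ so that $\g=\m$ for $t,|x|\le10r_0$, and put $t_0=3r_0/2$. On $r_0\le r\le4r_0$, for small $|u|$, the rescaled form
\[
(t,x)=(u+r,r\theta)+\de\,Y(\de/r,\theta)
\]
of \eqref{Phi} defines Bondi--Sachs coordinates for $\m$. Continue them along the null generators to Bondi--Sachs coordinates for $\g$. By Definition \ref{def:background}(2), this is possible in a fixed neighbourhood of $\HH$, up to a time between $T'$ and $T$. The coordinates are smooth in $\de\ge0$. For $\de=0$ we have $\HH=\{u=0\}$, and there $-\nabla u=\dot\gamma_{(1,\theta)}$.

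Put $s=u/\de$. In this subsection, \emph{smooth} means smooth in $(\de,s,r,\theta)$ up to $\de=0$, and $0\le s\le u_1+1$. The components of the background are smooth. By \eqref{falloff}, those of the rescaled source differ from them, for $r\le4r_0$, by $\de$ times smooth functions which vanish for $s\ge u_1$. Hence the values of
\begin{equation}\label{bdry}
\beta,\ b,\ \pr_rb,\ V,\ \pr_uh\qquad\text{at }r=r_0
\end{equation}
in the rescaled source are smooth. We use them as boundary values.

Write $h=\mathring\gamma\exp\psi$ with $\psi$ symmetric and tracefree. By (B1) and (B2), the main equations determine $\beta,b,V$ from $\psi$, and reduce to an equation
\begin{equation}\label{evol}
\pr_s\psi=\de\,\mathcal G(\psi).
\end{equation}
The operator $\mathcal G$ is built from derivatives in $(r,\theta)$, smooth functions, and the solution of linear differential equations in $r$ from $r_0$. So it maps smooth functions to smooth functions, and its value at a radius does not involve larger radii. If $\psi-\psi'$ is a smooth multiple of a function of $(\de,s)$, then $\mathcal G(\psi)-\mathcal G(\psi')$ is a smooth multiple of the same function.

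Given smooth data at $s=s_*$, the successive differences in the Picard iteration for \eqref{evol} are therefore divisible by increasing powers of $\de(s-s_*)$. By Borel summation there is a smooth $\psi$ which takes these data and solves \eqref{evol} up to an error divisible by every power of $\de(s-s_*)$. The same induction shows that $\psi$ is unique up to such errors. It also shows that two solutions modulo $O(\de^\infty)$ which agree modulo $O(\de^\infty)$ for one $s$ do so for all $s$. We use this twice.

First take $s_*=u_1+1$, with the data of the background, and call the result $\psi_1$. By uniqueness, $\psi_1$ agrees modulo $O(\de^\infty)$ with the background for $s\ge u_1$, and with the source for $r\le4r_0$. Change it by $O(\de^\infty)$ so that it equals the source for $r\le3r_0$.

Next take $s_*=0$, with the data $\psi_1|_{s=0}$, and call the result $\psi_2$. Let $\mathcal I$ be the space of smooth functions divisible by every power of $\de s$. It is stable under all derivatives and under division by $\de$. We have $\psi_2=\psi_1+O(\de^\infty)$. For $r\le3r_0$, the function $\psi_2$ agrees with the source modulo $\mathcal I$. The corresponding metric solves the main equations modulo $\mathcal I$. By (B3), integrated from $r_0$, its whole Ricci tensor lies in $\mathcal I$.

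Using cutoffs, change $(\psi_2,\beta,b,V)$ by elements of $\mathcal I$ so that the metric equals the source for $r\le2r_0$ and the background for $s\ge u_1+1/2$. Continue it by $\g$ into the interior of the cone. This gives a metric $\gapp$ on the solid region $\DD_\de\subset\{t_0\le t\le T'\}$ with null lateral boundary $\{s=0\}$. Its Ricci tensor is $O(\de^\infty)$, vanishes near $t=t_0$, and vanishes to infinite order on $\{s=0\}$.

\subsection{The leading term}

At $\de=0$, the function $\psi_2$ and the first four values in \eqref{bdry} are those of the background. So $\gapp-\g$ is $\de$ times a smooth tensor. Let $\de h^1$ be the leading part of the change in $h$. Subtracting the equations (B2) for $\gapp$ and $\g$ at $\de=0$ gives
\[
[\pr_r(r\,\pr_sh^1)]^{\mathrm{tf}}=0 .
\]
Moreover $h^1=c(s,\theta)/r$ near $r_0$, and $h^1=0$ for $s\ge u_1$. By \eqref{isometry},
\[
h^1=r^{-1}\,\Pi(r,\theta)\,c(s,\theta),
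\]
where $\Pi$ is a linear isometry from $\mathring\gamma$-tracefree to $h$-tracefree tensors. All the other leading terms of $\gapp-\g$ contain a factor $du$.

Let $n$ be the $\g$-unit normal of the $t$-slices. Define $H$ from $r^2h^1_{AB}d\theta^Ad\theta^B$ by replacing $d\theta^A$ with $d\theta^A-\frac{n(\theta^A)}{n(u)}du$. Then $H$ is tracefree and annihilates $n$ and $\nabla u$. Since $\g$ is close to $\m$, its Cartesian components satisfy
\begin{equation}\label{Hbound}
|\pr_s^jH|\lesssim r^{-1}|\pr_s^jc|,\qquad j=0,1,2 .
\end{equation}
The extension of $c$ defines $H$ for all $s\in\R$.

Call a tensor a \emph{profile} if its Cartesian components are smooth in $(\de,s,r,\theta)$ and have compact support in $s\in\R$. Integrating the terms with a factor $du$ in $s$, starting from large $s$, we can write for $s\ge0$
\begin{equation}\label{ansatz}
\gapp=\g+\de\big(H-2\,du\,\pr_s\Xi^\flat\big)+\de^2G .
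\end{equation}
Extend the vector field $\Xi$ and the tensor $G$ to profiles in any way. Then \eqref{ansatz} defines $\gapp$ on all of $[t_0,T']\times\R^3$.

\subsection{Correction to an exact solution}\label{sec:exact}

Let $\mathbf e$ be $\Ric(\gapp)$ in $\DD_\de$ and zero outside. It is smooth and $O(\de^\infty)$. We solve
\begin{equation}\label{reduced}
\Ric(\g')-\tfrac12\mathcal L_W\g'=\Ric(\gapp)-\mathbf e,\qquad W^\mu=\g'^{\alpha\beta}\big(\Gamma[\g']-\Gamma[\gapp]\big)^\mu_{\alpha\beta},
\end{equation}
with $\g'=\gapp$ near $t=t_0$. For $\mathbf d=\g'-\gapp$ this is a quasilinear wave system
\[
\g'^{\alpha\beta}\pr_\alpha\pr_\beta\mathbf d=\mathsf A\,\pr\mathbf d+\mathsf B\,\mathbf d+2\mathbf e .
\]
The coefficients are smooth functions of $\gapp,\pr\gapp,\mathbf d,\pr\mathbf d$, and $\mathsf B$ also depends affinely on $\pr^2\gapp$. Since $\DD_\de$ is a future set for $\gapp$, we have $\mathbf d=0$ outside $\DD_\de$.

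Let $e_j(t)$ be the usual energy norm, comparable to $\|\pr\mathbf d(t)\|_{H^j}$. Assume $e_3\le\de$ as a bootstrap hypothesis. By \eqref{ansatz}, $\pr\g'$ and $\mathsf A$ are bounded. In $\DD_\de$, the coefficient $\mathsf B$ is $O(\de^{-1})$ on the shell $\{0\le s\le u_1+1\}$ and bounded elsewhere. The shell has thickness $O(\de)$, and $\mathbf d$ vanishes on its outer boundary. So the Poincar\'e inequality gives
\[
\|\mathsf B\,\mathbf d(t)\|_{L^2}\le Ce_0(t).
\]
The energy inequality now shows that $e_0=O(\de^\infty)$.

After commuting with $j\geq1$ spatial derivatives, the terms of top order have bounded coefficients. The other terms have coefficients of polynomial size in $1/\de$. By the Moser estimates,
\[
\dot e_j\le C_je_j+\de^{-C_j}e_{j-1}+O(\de^\infty).
\]
Hence $e_j=O(\de^\infty)$ for all $j$. This closes the bootstrap. The solution exists up to $T'$, and $\mathbf d=O(\de^\infty)$.

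In $\DD_\de$ the right-hand side of \eqref{reduced} is zero. There the Bianchi identity gives $\Box W^\mu+\Ric^\mu{}_\nu W^\nu=0$. Outside $\DD_\de$ we have $W=0$, so this equation holds everywhere. As $W=0$ near $t_0$, it follows that $W=0$. Thus $\g'$ is vacuum in $\DD_\de$, and $\{s=0\}$ is null for $\g'$.

\subsection{The data on the final slice}\label{sec:slice}

We obtain $\g_\de$ from $\g'$ by three small changes of coordinates. Each is cut off so that it is supported near $t=1$, and $\DD_\de$ is carried along.

\emph{First}, pull back by $\mathrm{id}+\de^2\Xi$. This cancels the term with $\Xi$ in \eqref{ansatz}. Near $t=1$ the metric becomes
\begin{equation}\label{final}
\g+\de H+\de^2\,(\text{profile})+O(\de^\infty).
\end{equation}
The leading change of $k$ is a multiple of $\pr_sH$, which is tracefree. So, near $\DD$, the mean curvature of $\{t=1\}$ is $\de$ times a profile, up to $O(\de^\infty)$.

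\emph{Second}, replace the slice by a graph $t=1+\sum_{j\ge1}\de^{j+2}\tau_j(s,\theta)$. The $j$-th term changes the mean curvature by $\de^j\mu(\theta)\pr_s^2\tau_j+O(\de^{j+1})$, where $\mu\ne0$ because $du$ does not vanish on the slice. Determine the $\tau_j$ in turn, by integrating twice from large $s$. Take a Borel sum and cut it off where $s<-1$. The mean curvature of the graph is $O(\de^\infty)$ in $\DD_\de$. Shift $t$ so that the graph becomes $\{t=1\}$. The form \eqref{final} is preserved.

\emph{Third}, solve the maximal surface equation for a graph over $\DD_\de\cap\{t=1\}$ with zero boundary values. In vacuum, its linearisation in the normal displacement is $\Delta-|k|^2$, up to $O(\de^\infty)$. By the Poincar\'e inequality and elliptic regularity, this operator has an inverse of polynomial size in $1/\de$ in every Sobolev space. The nonlinear terms obey polynomial bounds, and the error is $O(\de^\infty)$. The contraction principle therefore gives a solution of size $O(\de^\infty)$. Extend it to $\R^3$ with compact support and shift $t$ again.

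The resulting metric $\g_\de$ satisfies parts (1) and (2) of Theorem \ref{thm:insertion}, and has the form \eqref{final} near $t=1$. It remains to prove (3).

By \eqref{final}, the difference $v_\de=v[\g_\de]-v[\g]$ is a profile up to $O(\de^\infty)$. So it tends to zero in $L^2\cap L^4$. Its leading term is bounded by a universal multiple of $|\pr u|\,|\pr_sH|$. The leading term of its gradient is bounded by a universal multiple of $\de^{-1}|\pr u|^2|\pr_s^2H|$.

On $\HH\cap\{t=1\}$, both $|\pr u|$ and the length of the spatial gradient of $u$ are comparable to $E(\theta)$, and the area element is $r^2d\om$. So, as $\de\to0$, the volume element of the slice is comparable to $\de\,E^{-1}r^2\,ds\,d\om$. With \eqref{Hbound} we get
\begin{align*}
\limsup_{\de\to0}\de^{-1}\|v_\de\|_{L^2}^2&\lesssim\int E\,|\pr_sc|^2\,ds\,d\om,\\
\limsup_{\de\to0}\de\,\|v_\de\|_{H^1}^2&\lesssim\int E^3|\pr_s^2c|^2\,ds\,d\om .
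\end{align*}
Now \eqref{cost} follows from \eqref{interp}, and Theorem \ref{thm:insertion} is proved. \qed

\section{Backgrounds with a large red-shift}\label{sec:lenses}

Let $\Omega_\eta\subset S^2$ be the set of directions within an angle $\eta$ of $e_3$ or of $-e_3$. Here we establish Step B.

\begin{theorem}[Red-shift theorem]\label{thm:redshift}
For every sufficiently small $\eta>0$ and every $\varepsilon'>0$ there is a background $\g$ with
\[
\|v[\g]\|_{L^4}+\|v[\g]\|_{B_q}<\varepsilon'\qquad\text{and}\qquad\sup_{\Omega_\eta}E\lesssim\eta .
\]
\end{theorem}

\subsection{One lens}

\begin{lemma}\label{lem:lens}
For small $|\ep|$ there are sources $\g^\ep$, defined on open subsets of $\R^{1+3}$ in coordinates which extend those of the outer region, with the following properties.
\begin{enumerate}
\item $\g^\ep=\m$ near the origin, $|\g^\ep-\m|\lesssim|\ep|$ and $\NN(c)\lesssim|\ep|$.
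\item The future light cone of the origin is smooth and embedded, and has positive expansion. For large $r$ it is a graph $u=F(1/r,\theta)$, with $F$ smooth and positive up to $1/r=0$.
\item For a future null vector $\xi$ at the origin, let $T_\ep(\xi)=\lambda_\infty(1,\theta_\infty)$, where $\lambda_\infty=\lim\dot r$ and $\theta_\infty=\lim\theta$ along its geodesic. Then $T_\ep$ is homogeneous of degree one and smooth in $(\ep,\xi)$, with $T_0=\mathrm{id}$. Moreover
\begin{equation}\label{generator}
\pr_\ep T_\ep|_{\ep=0}=X-\tfrac12(\Div X)\,\lambda\pr_\lambda
\end{equation}
for a vector field $X$ on $S^2$ with $\Div X(e_3)+\Div X(-e_3)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take \eqref{RT} with $a=\ep$. Let $o$ be the point $(w,\rho,z)=(-2,1,0)$. Consider the null vectors
\[
\xi_1=\pr_{X^-},\qquad\xi_2=\pr_{X^+}+8\pr_{X^-}+4\pr_{X^1}
\]
at $o$. Choose inertial coordinates $(t,x)$ with origin $o$ in which they are positive multiples of $(1,e_3)$ and $(1,-e_3)$.

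\emph{Parts (1) and (2).} Restrict $\g^\ep$ to $\{t-|x|>-2u_*\}$, where $u_*>0$ is so small that the closure of this cone lies in $\{X^+>0\}$. In the conformal completion, this closure meets $\{-1\le w\le0\}$ in a compact subset of the chart $(w,\ell,z)$. By \eqref{RTconf}, we have a smooth family of perturbations of the completed Minkowski metric, supported away from $o$ and from timelike infinity. In particular $\g^\ep$ is a source.

Take the cut on which the Bondi time that extends $t-|x|$ equals $-u_*$. The Bondi--Sachs coordinates exist for $r\ge R$, with $R$ independent of $\ep$. They are $O(\ep)$-close to those of Minkowski space, and equal to them at late retarded times. Interpolate between the two coordinate systems in $R\le r\le2R$, and then replace $R$ by $2R$. Part (1) follows from \eqref{falloff} and smooth dependence on $\ep$.

In the completion, the light cone of $o$ is $O(\ep)$-close to the Minkowskian one and equal to it near $o$. This gives (2), apart from the sign of the expansion, and also the smoothness of $T_\ep$.

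Let $\sigma$ be the affine parameter for the initial vector $(1,\om)$, and let $A\,d\om$ be the area element of the cone. By conformal covariance, the shear satisfies $|\hat\chi|\lesssim|\ep|(1+\sigma)^{-2}$. The Raychaudhuri equation $(\sqrt A)''=-\frac12|\hat\chi|^2\sqrt A$ gives
\begin{equation}\label{area}
(\sqrt A)'=1+O(\ep^2).
\end{equation}
So the expansion is positive.

\emph{Part (3).} As $\sigma\to\infty$, the ratio $A/\sigma^2$ tends to $\lambda_\infty^2$ times the Jacobian of $\om\mapsto\theta_\infty$. By \eqref{area} this product is $1+O(\ep^2)$, which proves \eqref{generator}. Since $\xi_1$ and $\xi_2$ have opposite directions, it follows that
\[
\pr_\ep\,\m(T_\ep\xi_1,T_\ep\xi_2)\big|_{\ep=0}=-\tfrac12\big(\Div X(e_3)+\Div X(-e_3)\big)\,\m(\xi_1,\xi_2).
\]

We compute the left-hand side directly. Both geodesics end in the flat region $\{w>0\}$, so $T_\ep\xi_i$ are their final tangent vectors. The first geodesic is \eqref{axis}, whence $T_\ep\xi_1=\pr_w$. Thus $\m(T_\ep\xi_1,T_\ep\xi_2)$ is the final value of the momentum $p_w=\g^\ep(\dot\gamma,\pr_w)$ of the second geodesic. It satisfies
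\[
\dot p_w=-\rho\,\pr_w^2\phi\,\dot w^2+\rho^2e^{2\phi}\,\pr_w\phi\,|\dot z|^2 .
\]
For $\ep=0$ the second geodesic is $\rho=1+\sigma$, $w=6-8/\rho$, $z=(1+w/2,0)$. Along it $\rho\dot w=6-w$ and $\rho^2|\dot z|^2=2\dot w$. To first order in $\ep$, the total change of $p_w$ is therefore
\[
\frac\ep4\int\big((w-6)f''+2f'\big)(w+2)^2\,dw=\frac\ep2\int(w-6)f\,dw .
\]
The last integral is negative, which completes the proof.
\end{proof}

\subsection{Inserting a lens}

\begin{lemma}\label{lem:step}
Apply Theorem \ref{thm:insertion} to a background $\g$ and the source $\g^\ep$. For small $\de$, the metric $\g_\de$, restricted to $t\ge1/2$, extends to a background. Its frequency function converges to $E\circ T_\ep$ as $\de\to0$, uniformly on $S^2$.
\end{lemma}

\begin{proof}
Continue $\g_\de$ to $0\le t\le t_0$ by the rescaled source. Away from the solid light cone of the origin and from $\{t\ge1/2\}$, patch the result with $\m$ by a partition of unity. Condition (1) of Definition \ref{def:background} holds since $|\ep|$ is small. The light cone has the required properties up to times near $t_0$, by Lemma \ref{lem:lens}.

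To follow the cone further, we use the metric $\g'$ of Section \ref{sec:exact}. Near $t_0$ the cone is the graph $s=F(\de/r,\theta)$. A graph $s=S(r,\theta)$ is null if
\[
\g'^{uu}-2\de\big(\g'^{ur}\pr_rS+\g'^{uA}\pr_AS\big)+\de^2\,\g'^{-1}(dS,dS)=0 .
\]
Here $\g'^{uu}$ and $\g'^{uA}$ are $O(\de^\infty)$, because $\gapp$ has the form \eqref{BS}. After division by $\de$, the equation converges smoothly in the variables $(s,r,\theta)$ to a nonzero multiple of $\pr_rS=0$. By the method of characteristics, $S$ exists up to $t=T'$ and converges smoothly to $F(0,\theta)>0$.

So the cone stays in the interior of $\DD_\de$. The cone, its generators and its induced metric converge smoothly to those of $\HH$. The coordinate changes of Section \ref{sec:slice} do not affect this, and they tend to the identity in $C^1$. This proves conditions (2) to (4) of Definition \ref{def:background}.

The momentum of a generator is $p=-\mu\,d(u-\de S)$ for a function $\mu$. In particular $p_r$ and $p_A$ are $O(\de\mu)$. The $u$-derivatives of $\g'^{\alpha\beta}$ are bounded, and that of $\g'^{uu}$ is $O(\de^\infty)$. Hence
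\[
\dot\mu=\tfrac12\,\pr_u\g'^{\alpha\beta}p_\alpha p_\beta=O(\de\mu^2).
\]
For the generator with initial vector $\xi$, the values of $\mu$ and $\theta$ at $t=t_0$ tend to $\lambda_\infty$ and $\theta_\infty$. The same is therefore true at $t=1$. There the tangent vector converges to that of the background geodesic with initial vector $T_\ep(\xi)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:redshift}}

Let $G\subset O(3)$ be the group of order $16$ generated by the sign changes of the coordinates and the exchange of $x^1$ and $x^2$. For $Q\in G$, the image of the lens under $Q$ is a source with the map $QT_\ep Q^{-1}$, and Lemma \ref{lem:step} applies to it.

The vector field $\sum_QQ_*X$ is $G$-invariant. So it vanishes at $\pm e_3$, and its linearisation at both points is the same scalar $\alpha$. By Lemma \ref{lem:lens}(3), $\alpha\ne0$. Put $\bar X=\alpha^{-1}\sum_QQ_*X$, and let $\Psi_\kappa$ be the flow of $\bar X-\frac12(\Div\bar X)\lambda\pr_\lambda$ on null vectors.

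Let $\vartheta$ be the angle to the nearer pole. Along the flow,
\[
\dot\vartheta=\vartheta+O(\vartheta^2),\qquad\dot\lambda/\lambda=-1+O(\vartheta).
\]
Put $\kappa=\log(\vartheta_0/\eta)$, with $\vartheta_0$ a small constant. An orbit which starts in $\Omega_\eta$ satisfies $\vartheta\le2\eta e^{\kappa'}$ at all times $\kappa'\le\kappa$. Integrating the equation for $\lambda$ gives
\begin{equation}\label{flow}
\sup_{\Omega_\eta}E_0\circ\Psi_\kappa\lesssim e^{-\kappa}\lesssim\eta .
\end{equation}

Let $N$ be large and $\ep=\kappa/(\alpha N)$. Let $T^1,\dots,T^{16N}$ run $N$ times, in a fixed order, through the sixteen maps $QT_\ep Q^{-1}$. The composition over one cycle is $\Psi_{\kappa/N}+O(\ep^2)$. By the convergence of Euler's method,
\begin{equation}\label{euler}
T^1\circ\dots\circ T^{16N}\to\Psi_\kappa\qquad\text{as }N\to\infty,
\end{equation}
uniformly on unit null vectors. Each map changes $\lambda$ by a factor $1+O(\ep)$. So all the functions $E_0\circ T^1\circ\dots\circ T^j$ are bounded on $S^2$ by a constant $C_\kappa$ independent of $N$.

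Starting from Minkowski space, insert the $16N$ lenses one after the other by Lemma \ref{lem:step}. Choose each scale $\de_j$ small in terms of the background already constructed. We can then ensure that the $j$-th frequency function is at most $2E_0\circ T^1\circ\dots\circ T^j$, and that the final $L^4$ norm is less than $\varepsilon'/2$. By \eqref{cost} and \eqref{orth}, we can also ensure that the final background satisfies
\[
\|v[\g]\|_{B_q}^q\lesssim N\,\big(C_\kappa\,\kappa/N\big)^q .
\]
Since $q>1$, the right-hand side tends to zero as $N\to\infty$. In view of \eqref{flow} and \eqref{euler}, the theorem follows by taking $N$ large. \qed

\section{A source containing a past-trapped sphere}\label{sec:collision}

We turn to Step C.

\begin{theorem}[Collision theorem]\label{thm:collision}
There is a constant $C_0$ with the following property. Let $a>0$ be small, and let $\eta>0$ be small in terms of $a$. Then there is a source, with a cut and an extended radiation field $c$, such that:
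\begin{enumerate}
\item $c$ is supported in $\R\times\Omega_{C_0\eta}$, and $\NN(c)\lesssim a/\eta$.
\item The source contains an embedded past-trapped sphere $K$.
\item $K$ lies in an open future set $O$ which, outside a relatively compact subset of the source, is contained in the interior of the outer region. Every future-inextendible causal curve in $O$ enters the outer region and has $t\to\infty$.
\end{enumerate}
\end{theorem}

\subsection{Colliding plane waves}

On $[-2,\infty)$ let $A_1,A_2$ solve
\[
A_1''=-2af'A_1,\qquad A_2''=2af'A_2,\qquad A_i=1\ \text{on }[0,\infty).
\]
Define $\tilde A_i$ in the same way, with $2a$ in place of $a$. Consider
\begin{equation}\label{rosen}
-2du^+du^-+\sum_{i=1}^2A_i(u^-)^2\tilde A_i(u^+)^2\,dy_i^2
\end{equation}
on the part of $\{u^\pm>-2\}$ where $u^+\ge0$ or $u^-\ge0$. It is a vacuum metric made of two plane waves, and it is flat for $u^\pm\ge0$.

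Its development into the square $u^\pm\le0$ has the form $-2e^{\alpha_0}du^+du^-+\sum_ie^{2\alpha_i}dy_i^2$, with coefficients depending on $u^\pm$ only \cite{Sz}. The function $e^{\alpha_1+\alpha_2}$ solves the one-dimensional wave equation. Then $\alpha_1-\alpha_2$ solves a linear wave equation, and $\alpha_0$ is found by integration.

For small $a$ we thus obtain a smooth vacuum spacetime $\PP$ on $\{u^\pm>-3/2\}$, $y\in\R^2$. Up to $O(a^2)$ in $C^3$, its metric is the flat one plus the two linearised waves.

\begin{lemma}\label{lem:trapped}
For small $a>0$, the spacetime $\PP$ contains an embedded past-trapped sphere.
\end{lemma}

\begin{proof}
All expansions are taken towards the past. Let $\mathcal C$ be the past light cone of the point $u^+=u^-=L$, $y=0$, where $L\gg a^{-2}$.

\emph{Step 1: $\mathcal C$ has negative expansion where $-5/4\le\min(u^+,u^-)\le-11/10$.} Normalise a generator by $\dot u^++\dot u^-=-1$ at the vertex. Suppose that $\dot u^-\le\dot u^+$ there; the other case is symmetric. The generator reaches $u^-=0$ at some $u^+=b\ge0$, and there the null second fundamental form of $\mathcal C$ is $O(1/L)$. It has crossed the first wave after a further affine length of at most $3$. During this time it stays $O(a)$-close to the straight line on which $u^+=b+\mu u^-$, where $\mu\in[0,1]$.

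The tidal curvature along the generator is $a\mathsf R+O(a^2)$. Here $\mathsf R$ is the sum of two tracefree matrices, one from each wave. Up to a common nonzero factor, their norms are
\[
|f'(u^-)|\qquad\text{and}\qquad\nu\mu^2|f'(b+\mu u^-)|,
\]
with $\nu=2$, or $\nu=1/2$ in the symmetric case.

These two functions cannot agree for all $u^-\in[-1,0]$. If $b>0$, the second vanishes near $u^-=0$ and the first does not. If $b=0$ and $\mu=1$, we use $\nu\ne1$. If $b=0$ and $\mu<1$, then iterating the identity would give $f'=0$, because $f$ vanishes to infinite order at $0$. So $\mathsf R$ does not vanish identically on this segment.

The parameters $b\in[0,2]$ and the direction range over a compact set, and larger $b$ behave like $b=2$. Hence the $L^2$ norm of the primitive of $\mathsf R$ on the segment has a uniform positive lower bound. By the Riccati equation, the shear is $-a\int\mathsf R+O(a^2+1/L)$. By the Raychaudhuri equation, the expansion after the crossing is at most $C/L-a^2/C$, which is negative.

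The same estimates show that, between $\min(u^+,u^-)=0$ and $-5/4$, the cone is $C^1$-close to a null plane on sets of bounded diameter. So it is embedded there.

\emph{Step 2: two trapped discs.} The null hypersurface $\{u^-=-6/5\}$ has zero expansion where $u^+\ge0$. Replace it by the nearby null hypersurface through the surface
\[
\{u^+=3L,\ u^-=-6/5+\mu'|y|^2\}.
\]
For small $\mu'>0$, this is smooth and close to the original one on any given compact set. Its expansion starts at $-C^{-1}\mu'+O(\mu'^2)$, and stays negative by the Raychaudhuri equation. Do the same with $\{u^+=-6/5\}$.

Let $\sigma_-$ and $\sigma_+$ be the affine parameters at which the generators of $\mathcal C$ cross these two hypersurfaces. We define them on the open sets of generators for which the crossing occurs in $\{u^\pm>-5/4\}$. These sets cover $S^2$, and near the edge of each of them the other function is the smaller one. The graph of $\min(\sigma_-,\sigma_+)$ lies in the region of Step 1. On each of its two smooth parts, both null expansions are negative.

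\emph{Step 3: smoothing the edge.} Up to a positive factor, the transversal expansion of a graph $\sigma(\om)$ in $\mathcal C$ is
\[
\gamma^{AB}(\om,\sigma)\,\pr_A\pr_B\sigma+Q(\om,\sigma,d\sigma),
\]
where $\gamma$ is the induced metric and $Q$ is a quadratic polynomial in $d\sigma$; see \cite{KLR}. Put $\sigma=-\Lambda^{-1}\log(e^{-\Lambda\sigma_-}+e^{-\Lambda\sigma_+})$, and let $\varpi_\pm=e^{\Lambda(\sigma-\sigma_\pm)}$, so that $\varpi_-+\varpi_+=1$. Then
\[
d\sigma=\sum\varpi_\pm\,d\sigma_\pm,\qquad\pr^2\sigma=\sum\varpi_\pm\,\pr^2\sigma_\pm-\Lambda\varpi_-\varpi_+(d\sigma_--d\sigma_+)^{\otimes2}.
\]
The value of $Q$ at $d\sigma$ exceeds the weighted mean of its values at $d\sigma_\pm$ by at most $C\varpi_-\varpi_+|d\sigma_--d\sigma_+|^2$. Also $\varpi_\pm|\sigma-\sigma_\pm|=O(1/\Lambda)$. So the transversal expansion is negative for large $\Lambda$. Away from $\{\sigma_-=\sigma_+\}$, the function $\sigma$ is exponentially close to the minimum, and we patch the two with a cutoff. The resulting graph is the required sphere.
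\end{proof}

\subsection{Proof of Theorem \ref{thm:collision}}

\emph{Step 1: two boosted waves.} In the metric \eqref{RT} substitute
\begin{equation}\label{penrose}
X^+=1+\eta^2x^+,\qquad X^-=x^-,\qquad X^\perp=\eta x^\perp,
\end{equation}
and multiply by $\eta^{-2}$. This is a translation, a boost with factor $1/\eta$, and a dilation by $1/\eta$. It turns $\m$ into $-2dx^+dx^-+|dx^\perp|^2$. As $\eta\to0$, the metric $\eta^{-2}\g^a$ converges smoothly on compact sets to the plane wave
\begin{equation}\label{brinkmann}
-2dx^+dx^-+|dx^\perp|^2-2af'(x^-)(x_1^2-x_2^2)(dx^-)^2 .
\end{equation}
Call $\eta^{-2}\g^a$ the first wave. The second wave is defined in the same way, with $x^+$ and $x^-$ exchanged and with $2a$ in place of $a$.

Let $\FF$ be the intersection of the flat regions $\{w>0\}$ of the two waves. It is the common future of two points in Minkowski space, and we put $\tau=x^++x^-$ on it.

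For small $a$, the metric $\g^a$ has an optical function $\rho_*=\rho+O(a)$ on $\{w\ge-2,\ |z|\le4,\ 1/2\le\rho\le2\}$ which equals $\rho$ for $w\ge0$. On this set extend $\tau$ by
\[
\tau=x^-+\eta^{-2}(\rho_*-1).
\]
Its gradient is timelike for small $\eta$, since $\g^a(dX^-,d\rho_*)=-1+O(a)$ and $\g^a(dX^-,dX^-)=O(a)$. We count points with $\rho>2$ as having $\tau>20$. Let
\[
\WW_1=\{-2<w\le0,\ |z|<4,\ \rho>1/2,\ \tau>19\}
\]
in the first wave, and define $\WW_2$ in the second wave in the same way.

A point on the cone $\{w=0\}$ of the first wave lies in the flat region of the second exactly when $x^+>x^-$. On $\WW_1\cap\{w=0\}$ we have $x^-<8(1+\eta^2x^+)$ and $x^++x^->19$, so this holds for small $\eta$. We can therefore attach $\WW_1$ and $\WW_2$ to $\FF\cap\{\tau>19\}$ along disjoint parts of its boundary. By \eqref{RTconf}, the resulting vacuum spacetime $M_\eta$ is a source.

\emph{Step 2: the collision.} The line \eqref{axis} is a generator of $\{\rho_*=1\}$, and $d\rho_*=d\rho$ along it. By Taylor's formula, $\eta^{-2}(\rho_*-1)$ converges smoothly on compact sets as $\eta\to0$. The limit is the optical function of \eqref{brinkmann} which equals $x^+$ for $x^-\ge0$. This is the coordinate $u^+$ in the standard transformation
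\[
x^-=u^-,\qquad x_i=A_iy_i,\qquad x^+=u^++\tfrac12\sum A_iA_i'y_i^2,
\]
which takes \eqref{brinkmann} to $-2du^+du^-+\sum A_i^2dy_i^2$. The second wave is treated in the same way. So $(M_\eta,\tau)$ converges smoothly on compact sets to the part $\{\tau>19\}$ of \eqref{rosen}, with $\tau=u^++u^-$.

Fix the sphere of Lemma \ref{lem:trapped}. Choose a relatively compact open subset $S$ of $\PP\cap\{\tau=20\}$ whose past domain of dependence contains a neighbourhood of the part of the sphere with $\tau\le20$. Regard $S$ as a subset of $M_\eta$, and attach its past Cauchy development to $M_\eta\cap\{\tau>20\}$. The result is our source. By Cauchy stability \cite[Section 7.6]{HE}, its metric converges smoothly to that of $\PP$ near the sphere. So for small $\eta$ it contains a past-trapped sphere $K$. This proves (2).

\emph{Step 3: the future of $K$.} Let $O$ be the chronological future of a small compact neighbourhood of $K$. Future causal curves from this neighbourhood reach $\{\tau\ge20\}$ within a set which is bounded in the coordinates $(x^\pm,x^\perp)$, uniformly in $\eta$. Afterwards they stay in $\{\tau\ge20\}$. In $\WW_1$ they start with $w\ge-7/4$, and with $(\rho,z)$ close to $(1,0)$, by \eqref{penrose}.

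The function $w$ does not decrease along causal curves. The conformal metric \eqref{RTconf} is $O(a)$-close to $2dw\,d\ell+|dz|^2$, whose causal curves satisfy $|\Delta z|^2\le2|\Delta w||\Delta\ell|$. So these curves remain in
\[
\{-7/4\le w\le0,\ |z|\le3,\ \tau\ge20\}
\]
until they end on $\scri$ or pass into $\FF$. Together with its points on $\scri$, this set is compact. The same holds in $\WW_2$. Curves in $\FF$ stay there and end on $\scri$ or at timelike infinity.

It follows that $O$ has compact closure in the conformal completion, with timelike infinity included. Choose a cut strictly to the past of this closure. Then (3) holds.

\emph{Step 4: the radiation field.} In the frame of the coordinates $X$, the radiation field of $\g^a$ is smooth on $\{w\ge-3,\ |z|\le5\}\subset\scri$. It vanishes for $w\ge0$ and is $O(a)$ in $C^2$. Cut it off outside $\{w\ge-2,\ |z|\le4\}$.

The boost in \eqref{penrose} takes the null vector with components $(X^+,X^-,X^\perp)=(1,|z|^2/2,z)$ to $(\eta^{-1},\eta|z|^2/2,z)$. So the directions $|z|\le5$ go to directions within an angle $C_0\eta$ of a pole, with $\lambda\lesssim1/\eta$. By \eqref{boostlaw} with $L=1/\eta$, both integrals in the definition of $\NN$ are $\lesssim a^2/\eta^2$ for the transformed field.

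The second wave gives a field with the same bounds near the opposite pole. The sum of the two fields extends the radiation field of the source. This proves (1). \qed

\section{Extension at critical regularity}\label{sec:extension}

Put $\|v\|_*=\|v\|_{L^4}+\|v\|_{B_q}$. This norm also controls $\|v\|_{L^2}$.

\begin{theorem}[Extension theorem]\label{thm:extension}
There is $\varepsilon_0>0$ with the following property. Let $B$ be open and convex, with $\{|x|<1/2\}\subset B\subset\{|x|<2\}$. Let $(\bar g-e,\bar k)$ be smooth and compactly supported in $\R^3$. Assume that $(\bar g,\bar k)$ solves \eqref{constraints} on $B$, and that $\|(\pr\bar g,\bar k)\|_*\le\varepsilon_0$. Then there is a smooth asymptotically flat solution $(g,k)$ of \eqref{constraints} on $\R^3$ which equals $(\bar g,\bar k)$ on $B$ and satisfies
\[
\|g-e\|_{L^\infty}+\|(\pr g,k)\|_*\lesssim\|(\pr\bar g,\bar k)\|_* .
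\]
\end{theorem}

\begin{proof}
\emph{Step 1: the equations.} Use as unknowns $\mathsf h=(g-e)-\tr_e(g-e)\,e$ and an $e$-tracefree symmetric tensor $\pi$, and set $k=\pi-\frac13(\tr_g\pi)g$. With $v=(\pr\mathsf h,\pi)$, the constraints become
\[
P(\mathsf h,\pi)+\mathcal Q(\mathsf h,\pi)=0,
\]
where
\[
P(\mathsf h,\pi)=(\pr_i\pr_j\mathsf h_{ij},\,\pr_i\pi_{ij}),\qquad\mathcal Q=\pr\big(\mathsf a(\mathsf h)v\big)+\mathsf b(\mathsf h)(v,v).
\]
The coefficients are smooth and $\mathsf a(0)=0$. On $B$, the given data correspond to $\bar{\mathsf h}$ and $\bar\pi=\bar k-(\tr_e\bar k/\tr_e\bar g)\,\bar g$. We use these formulas on all of $\R^3$.

By the Sobolev inequalities, $\|\mathsf h\|_{L^6\cap L^\infty}+\|v\|_{L^3}\lesssim\|v\|_{L^2\cap L^4}$. When this is small, multiplication by a smooth function of $\mathsf h$ is bounded on $L^2$, $L^4$ and $H^1$, and so on $B_q$. It therefore suffices to estimate $v$.

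\emph{Step 2: a right inverse of $P$.} The adjoint of $P$ consists of the Hessian of a function $\varphi$ and the conformal Killing operator applied to a vector field $Z$. In dimension three, every third derivative of $Z$ is a constant linear combination of second derivatives of the latter operator. For test fields,
\[
\varphi(0)=\int_0^\infty\sigma\,\pr_\om^2\varphi(\sigma\om)\,d\sigma,\qquad Z(0)=-\frac12\int_0^\infty\sigma^2\,\pr_\om^3Z(\sigma\om)\,d\sigma .
\]
Average these formulas over $\om$ against a smooth bump function. As in \cite{MT} \cite{IMOT}, we obtain a fundamental solution of $P$ supported in any given cone. It is smooth away from the origin, and homogeneous of degree $-1$ for $\mathsf h$ and of degree $-2$ for $\pi$.

Choose finitely many smooth functions $\zeta_i$ which vanish near the origin, and which for $|x|\ge1/2$ are homogeneous of degree zero and sum to one. Let each be supported in a cone of half-angle $1/20$. Let $K_i$ be a fundamental solution supported in the same cone, and put
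\[
\mathcal SF=\sum_iK_i*(\zeta_iF).
\]

If $F$ vanishes on $B$, then $P\mathcal SF=F$, and $\mathcal SF$ vanishes on $B$. To see the second claim, suppose that $x+y\in B$, where $y$ makes an angle of at most $1/10$ with $x$, and $|x|\geq 1/2$. Then the ray from $x$ in the direction $-y$ meets $\{|x|<1/2\}$. So $x\in B$ by convexity.

Let $\mathcal S'F$ denote the tensor $v$ associated with $\mathcal SF$. Its kernels are homogeneous of degree $-2$. The Calder\'on--Zygmund and Hardy--Littlewood--Sobolev inequalities give, for $p=2,4$ and $1/p_*=1/p+1/3$,
\begin{equation}\label{Sbounds}
\|\mathcal S'(\pr F_1+F_2)\|_{L^p}\lesssim\|F_1\|_{L^p}+\|F_2\|_{L^{p_*}},\qquad\|\pr\mathcal S'F\|_{L^2}\lesssim\|F\|_{L^2}.
\end{equation}
The terms containing $\pr\zeta_i=O(1/|x|)$ are bounded by the dual of Hardy's inequality.

\emph{Step 3: the fixed point.} We solve
\begin{equation}\label{fixed}
(\mathsf h,\pi)=(\bar{\mathsf h},\bar\pi)-\mathcal S\big[P(\bar{\mathsf h},\bar\pi)+\mathcal Q(\mathsf h,\pi)\big]
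\end{equation}
among pairs which equal $(\bar{\mathsf h},\bar\pi)$ on $B$. For such pairs the bracket vanishes on $B$. So the right-hand side is again such a pair, and a fixed point solves the constraints on $\R^3$.

If $v\in L^2\cap L^4$, then $\mathsf a(\mathsf h)v\in L^2\cap L^4$ and $\mathsf b(\mathsf h)(v,v)\in L^1\cap L^2$, with quadratic bounds. By \eqref{Sbounds}, the map \eqref{fixed} is a contraction on a small ball in the norm $\|v\|_{L^2\cap L^4}$. The fixed point satisfies $\|v\|_{L^2\cap L^4}\lesssim\|\bar v\|_*$.

Apply to \eqref{fixed} any product of $j$ of the vector fields $\pr_l$ and $x_l\pr_m$. Their commutators with $\mathcal S$ are operators of the same type, because the kernels are homogeneous. The terms in which all $j$ fields fall on a single unknown carry a factor $O(\varepsilon_0)$ independent of $j$. The other terms are bounded by the same product estimates in terms of fewer fields. By induction on $j$, the iterates are bounded in $L^2\cap L^4$ together with all these derivatives. So the solution is smooth and asymptotically flat.

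\emph{Step 4: the critical norm.} Equation \eqref{fixed} reads $v=\bar v-\mathcal S'P(\bar{\mathsf h},\bar\pi)-\mathcal Tv$, where
\[
\mathcal Tv'=\mathcal S'\big[\pr(\mathsf a(\mathsf h)v')+\mathsf b(\mathsf h)(v,v')\big].
\]
By \eqref{Sbounds} and $H^1\subset L^6$, the linear operator $\mathcal T$ has norm $\lesssim\|\mathsf h\|_{L^\infty}+\|v\|_{L^3}\lesssim\varepsilon_0$ on both $L^2$ and $H^1$. The term $\mathcal S'P$ is bounded in terms of $\bar v$ on both spaces. By interpolation the same bounds hold on $B_q$. Since $v\in H^1$, we can absorb $\mathcal Tv$, and $\|v\|_{B_q}\lesssim\|\bar v\|_{B_q}$.
\end{proof}

\section{Proof of the main Theorem \ref{main}}\label{sec:proof}

\subsection{Construction of the data}

Choose $a>0$ small in terms of $\varepsilon$ and $q$. Choose $\eta$ small in terms of $a$, and take the source of Theorem \ref{thm:collision}. By Theorem \ref{thm:redshift} there is a background $\g$ with
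\[
\|v[\g]\|_*<a,\qquad\sup_{\Omega_{C_0\eta}}E\lesssim\eta .
\]
Insert the source into it by Theorem \ref{thm:insertion}. By \eqref{cost}, for small $\de$,
\[
\|v[\g_\de]\|_*\lesssim a+\frac a\eta\,\eta\lesssim a .
\]

Let $B$ be the interior of $\DD_\de\cap\{t=1\}$. For small $\de$ its boundary has positive Gauss curvature, so $B$ satisfies the hypotheses of Theorem \ref{thm:extension}. The data induced by $\g_\de$ solve \eqref{constraints} on $B$. We obtain a smooth asymptotically flat solution $(g,k)$ on $\R^3$ which extends them, with
\[
\|g-e\|_{L^\infty}+\|(\pr g,k)\|_{B_q}\lesssim a .
\]

\subsection{The development}

Take the set $O$ of Theorem \ref{thm:collision}(3), rescaled by $\de$. For small $\de$, its part with $t\ge t_0$ lies in the outer region. Remove its part with $t\ge t_0'$, where $t_0'$ is slightly larger than $t_0$. By Theorem \ref{thm:insertion}(2), what remains can be glued to the interior of $\DD_\de\cap\{t\le1\}$ along the overlap $t_0<t<t_0'$.

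The result is a vacuum spacetime which contains the past-trapped sphere $K$. Future causal curves in $O$ reach the overlap, and cannot leave $\DD_\de$ through its null boundary. So every future-inextendible causal curve ends on $B$. The spacetime is therefore a past Cauchy development of the data on $B$. By \cite{CBG} it embeds in the maximal development of $(g,k)$.

Replace $k$ by $-k$, which reverses time. The maximal development now contains a trapped sphere in the future of the initial slice. It is vacuum and has the noncompact Cauchy surface $\R^3$. By Penrose's theorem \cite{Pe1}, it has a future-incomplete null geodesic. This geodesic crosses the initial slice, and we normalise it to have unit energy there.

Its affine length from the slice is finite, and so is the Lorentzian distance from the slice to the sphere. The scaling \eqref{scaling} divides both by $\lambda$. It preserves $\|g-e\|_{L^\infty}$ and the homogeneous Besov norm of $(\pr g,k)$, and for $\lambda\ge1$ it decreases the $L^2$ norm of $(\pr g,k)$. So \eqref{small} holds for all $\lambda\ge1$ if $a$ is small. Taking $\lambda$ large completes the proof of Theorem \ref{main}. \qed

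\end{document}
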